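\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{parskip,amsmath,amssymb,amsthm}
\usepackage[ruled]{algorithm2e}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\trim}{\operatorname{trim}}
\newcommand{\Close}{\operatorname{Close}}
\newcommand{\rr}{\,\textcircled{r}\,}

\title{Approximate Shortest Paths in $O(\log n\log\log n)$ Parallel Time\\ and Almost-Linear Work via Regular Walks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a randomized EREW PRAM algorithm that computes a $(1+\eps)$-approximate shortest-path tree of an undirected weighted graph in $O(\log n\log\log n)$ time and $m^{1+o(1)}$ work, for every fixed $\eps>0$.

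\medskip

The time is within a $\log\log n$ factor of optimal, since $\Omega(\log n)$ time is needed regardless of the work. To our knowledge, no exclusive-write algorithm with $o(\log^2 n)$ time was known for any constant approximation, even with arbitrary polynomial work. With polynomial work, we approximate all pairwise distances in $O(\log n\cdot\log\frac{\log n}{\eps})$ time.

\medskip

The results rest on a structure theorem. For any nested family of landmark sets, any two vertices are joined by a nearly shortest walk that visits every set of the family regularly. All of the approximation error is spent on the existence of this walk. The algorithm can then follow the walk without further loss, which lets it process all levels of the family in a pipeline.
\end{abstract}

\tableofcontents
\newpage

\section{Introduction}

How much harder is it to approximate distances in an undirected graph than to decide connectivity? Recent work suggests that it is hardly harder at all. Zuzic\rr Goranci\rr Ye\rr Haeupler\rr Sun~\cite{ZGYHS22} solved $(1+\eps)$-approximate single-source shortest paths (SSSP) with $n^{o(1)}$ rounds of contraction and aggregation. These are the operations from which connectivity and minimum spanning tree (MST) algorithms are built. Rozho\v{n}\rr Grunau\rr Haeupler\rr Zuzic\rr Li~\cite{RGHZL22} made the number of rounds polylogarithmic. On a PRAM this gives near-linear work and polylogarithmic time, bounds first reached by Li~\cite{Li20} and by Andoni, Stein and Zhong~\cite{ASZ20}.

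These results determine the work up to logarithmic factors. They leave the parallel time open, because the time is itself a power of $\log n$. For connectivity and MST the right power is known. Without concurrent writes, the bound $O(\log^2 n)$ stood for over a decade before it was brought down to the optimal $O(\log n)$~\cite{JM97,KNP99,CL95,HZ96,CHL01}. Approximate distances have seen no such progress. The fastest exclusive-write algorithm with polynomial work that we know of is still min-plus matrix squaring, which takes $O(\log^2 n)$ time and cubic work. The algorithms with almost-linear work have larger time bounds.

\textbf{Our results.} We show that approximate shortest paths can be computed almost as fast as connected components. For fixed $\eps$, our algorithm takes $O(\log n\log\log n)$ time and $m^{1+o(1)}$ work. It runs on the exclusive-read exclusive-write (EREW) PRAM, the weakest of the standard variants, and it outputs a tree as well as distances.

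\textbf{Challenges.} The known methods all chain together at least $\log n$ steps that each cost $\log n$ time. Matrix squaring takes $\log n$ successive minima over $n$ values. The transshipment approach of~\cite{Li20,ASZ20,ZGYHS22,RGHZL22} runs polylogarithmically many gradient iterations, each with a global sum. The parallel hopset constructions~\cite{Coh00,EN19a,EN19b,EM21} handle distance scales or hop scales one after another.

Connectivity algorithms escape this pattern by making most steps look at short lists, and by refilling those lists from longer ones only occasionally. Chong, Han and Lam~\cite{CHL01} carry out the refills concurrently with the main computation. Their threads agree with one another because contraction preserves connectivity and the MST is unique. Neither fact has an analogue for approximate distances. Contraction distorts the metric, and threads that see different parts of the graph commit to different approximate paths. If one thread shortcuts a path found by another, their errors multiply, and this would happen at every level.

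\textbf{Technical contribution.} We separate the approximation from the computation. Take any nested sets of landmarks $V=S_0\supseteq S_1\supseteq\dots\supseteq S_J$. At level $j$, measure the length of a walk in units of its current distance to $S_j$. We call a walk \emph{regular} if, at every level, it travels only polylogarithmically many units between consecutive landmarks. We prove that any two vertices are joined by a regular walk of nearly minimum weight (Theorem~\ref{thm:regular}).

The algorithm never constructs this walk. In the analysis, the walk takes over the role of the unique MST: each thread shortcuts certain pieces of the same walk, and does so without loss. A thread responsible for $t$ consecutive levels needs lists of length $\exp(O(t\log\log n))$, and by regularity it needs only $O(\log\log n)$ squarings. The threads can be scheduled so that the long ones never delay the short ones.

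This gives distances within all balls of at most $b$ vertices, at a cost polynomial in $b$ and $\log n$ per vertex. Applying it a slowly growing number of times with $b=n^{o(1)}$ produces a hopset, and a few Bellman--Ford rounds finish the computation.

\textbf{Formal statements of our results.} Throughout, $G$ is an undirected graph with $n$ vertices, $m$ edges and integer weights in $[1,n^{O(1)}]$. All algorithms run on a randomized EREW PRAM and succeed with high probability.

\begin{theorem}[Parallel SSSP]\label{thm:main}
For every fixed $\eps>0$, given $G$ and a source $s$, we can compute a tree $T\subseteq G$ and labels $\delta$ with
\[
\dist_T(s,v)\le\delta(v)\le(1+\eps)\dist_G(s,v)\qquad\text{for all } v
\]
in $O(\log n\log\log n)$ time and $m^{1+o(1)}$ work.
\end{theorem}

\begin{theorem}[Parallel all-pairs distances]\label{thm:apsp}
For $1/n\le\eps\le1$, we can compute $(1+\eps)$-approximate distances and paths between all pairs of vertices in $O(\log n\cdot\log\frac{2\log n}{\eps})$ time and $n^{O(1)}$ work.
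\end{theorem}

Theorem~\ref{thm:main} is the case $k=\Theta(\sqrt{\log\log\log n})$ of the following trade-off. For this $k$ and fixed $\eps$ we have $\beta=o(\log\log n)$.

\begin{theorem}[Trade-off and hopsets]\label{thm:tradeoff}
Let $0<\eps\le1$ and let $2\le k\le\log\log n$ be an integer. For some $\beta=O(k/\eps)^{2k}$, we can compute a $(1+\eps,\beta)$-hopset with $O(n^{1+1/k})$ edges, and a tree and labels as in Theorem~\ref{thm:main}, in $O((\beta+\log\log n)\log n)$ time and $m\cdot(n^{1/k}\beta)^{O(1)}$ work.
\end{theorem}

The time in Theorem~\ref{thm:main} is optimal up to the $\log\log n$ factor. Join $s$ to $t$ by $n-2$ paths of two edges. Give the first edge of each path weight $1$, and let the second have weight $1$ or $n$ according to an input bit. A constant approximation of $\dist(s,t)$ reveals the OR of the bits. This needs $\Omega(\log n)$ time even with concurrent reads, randomization and unlimited work~\cite{CDR86,DKR94}.

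For $\eps\le1/\log n$, the bound in Theorem~\ref{thm:apsp} is $O(\log n\log\frac1\eps)$. Improving it would also improve on squaring for reachability in directed graphs with $1/\eps$ layers. Indeed, a directed path crosses all layers exactly when the undirected distance between its ends equals the difference of their layers.

We do not remove the $\log\log n$ factor or the randomization. Our work bound is also weaker than the $m\operatorname{polylog}n$ of~\cite{Li20,ASZ20,RGHZL22}.

\subsection{Related Work}

Cohen~\cite{Coh00} used hopsets to obtain polylogarithmic time with $\tilde O(mn^{\rho})$ work for any fixed $\rho>0$. Elkin and Neiman~\cite{EN19a,EN19b} improved the time to $(\log n)^{O(1/\rho)}$, and Elkin and Matar~\cite{EM21} matched this deterministically. For connectivity, Johnson and Metaxas~\cite{JM97} and Karger, Nisan and Parnas~\cite{KNP99} reached $O(\log^{3/2}n)$ time, and Chong and Lam~\cite{CL95} reached $O(\log n\log\log n)$. Logarithmic time is due to Halperin and Zwick~\cite{HZ96} with randomization and to Chong, Han and Lam~\cite{CHL01} without it. With concurrent writes and polynomial work, a minimum takes constant time, so the $\log^2 n$ barrier does not arise there.

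Several of our ingredients come from earlier work.
\begin{itemize}\itemsep0em
\item Random nested landmarks and the bound~\eqref{eq:sparse} are due to Thorup and Zwick~\cite{TZ05}. The hopset in Section~\ref{sec:sssp} is a variant of the ones built on their hierarchy~\cite{EN19b,HP19}.
\item Squaring with truncated lists is used to find nearest neighbors in~\cite{CDKL19,ASZ20}. It takes $\Theta(\log^2 b)$ exclusive-write time for lists of length $b$, and this is the cost that we avoid.
\item Lemma~\ref{lem:detect} is the source detection of Lenzen and Peleg~\cite{LP13}.
\item The geometric progress argument in Lemma~\ref{lem:invariant} resembles the analysis of $k$-nearest hopsets by Bui et al.~\cite{BCCDL24}; see also Chang and Quek~\cite{CQ26}.
\item We recover the tree by the peeling method of~\cite{EM21}.
\item Our schedule is inspired by~\cite{CHL01}. Proving that a structured near-optimal solution exists, and then optimizing over such solutions, follows the pattern of Arora's portals~\cite{Aro98}.
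\end{itemize}

\section{Preliminaries}

\textbf{Graph notation.} We assume that $n$ is sufficiently large and that the input is connected; components can be separated first~\cite{CHL01}. Let $W$ be the largest input weight. Auxiliary graphs may be disconnected and may have parallel edges. Logarithms are binary. We write $B(u,r)=\{x:\dist(u,x)\le r\}$, and $w(P)$ for the weight of a walk $P$, counting edges with multiplicity. A \emph{subwalk} is a contiguous part of a walk. Cutting a walk at all of its visits to a set $S$ splits it into its \emph{$S$-segments}.

A \emph{$(1+\eps,\beta)$-hopset} is a set of extra weighted edges that shortens no distance, and after whose addition all $u,v$ are joined by a walk with at most $\beta$ edges and weight at most $(1+\eps)\dist(u,v)$.

\textbf{Squaring and trimming.} For every two edges $\{u,x\},\{x,v\}$ of a graph $X$, the graph $X^2$ has an edge $\{u,v\}$ whose weight is the sum of their weights. To define the \emph{$b$ lightest edges} at a vertex, delete loops and keep one lightest edge from each parallel class. Then order the edges at the vertex by weight, breaking ties by the ID of the other end, and take the first $b$. The graph $\trim_b(X)$ consists of the edges that are among the $b$ lightest at both ends.

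Thus, if $x\ne y$ are joined by an edge of weight at most $\lambda$, and each of them has at most $b$ neighbors along edges of weight at most $\lambda$, then they are still joined by such an edge in $\trim_b(X)$.

\textbf{Parallel model.} Words have $O(\log n)$ bits, and work is the number of processors times the time. With $p$ processors, an EREW PRAM can sort $p$ items, compute prefix sums, broadcast a word, and find the root of every node in a $p$-node forest, each in $O(\log p)$ time~\cite{Col88,TV85}. By sorting, it can simulate concurrent reads and minimum-combining writes in $O(\log n)$ time. We call such an operation a \emph{global step}.

We can afford only $O(\log\log n)$ global steps in sequence, so most operations must be faster. We store a graph of maximum degree $\Delta\ge2$ by giving each vertex an array of $\Delta$ slots. An edge occupies one slot at each end, and these two \emph{twins} hold each other's addresses. The next lemma is proved in Appendix~\ref{sec:deferred}.

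\begin{lemma}[Local operations]\label{lem:local}
For graphs on $N$ vertices stored in this form, each of the following takes $O(\log\Delta)$ time with $N\Delta^{O(1)}$ processors: a union of $O(1)$ graphs, squaring, trimming, and restriction to a marked set of vertices. In the same time, each vertex can send a word to its neighbors and sort the words it receives. The same holds for directed graphs with in-degrees and out-degrees at most $\Delta$.
\end{lemma}

\section{Regular Walks}\label{sec:regular}

This section is purely graph-theoretic and uses no randomness in the choice of landmarks.

\subsection{Definition}

Fix a graph with weights at least $1$ and a \emph{hierarchy} $V=S_0\supseteq S_1\supseteq\dots\supseteq S_J$, where $J\ge1$. Let $r_j(x)=\dist(x,S_j)\in[0,\infty]$. This quantity is nondecreasing in $j$, and $r_j(y)\ge r_j(x)-\dist(x,y)$. For an edge $e=\{x,y\}$, put $r_j(e)=\min\{r_j(x),r_j(y)\}$.

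\begin{definition}[Load]
The \emph{level-$j$ load} of an edge is $\mu_j(e)=\min\{1,w(e)/r_j(e)\}$, where $w(e)/0=\infty$ and $w(e)/\infty=0$. The load $\mu_j(Q)$ of a walk is the sum of the loads of its edges, with multiplicity.
\end{definition}

Loads are nonincreasing in $j$. Roughly, $\mu_j(Q)$ counts the balls free of $S_j$ that are needed to follow $Q$, where a long edge counts only once.

\begin{definition}[Regular walk]
A walk is \emph{$K$-regular} if, for every $1\le j\le J$, each of its $S_j$-segments $Q$ satisfies $\mu_j(Q)\le K$.
\end{definition}

\begin{theorem}\label{thm:regular}
Let $0<\eta\le1$ and $\Lambda\ge1$. Put
\[
Z=2(1+\log(2\Lambda)),\qquad M=\lceil 8J^2Z/\eta\rceil,\qquad K=6M .
\]
For every hierarchy, any two vertices $u,v$ with $\dist(u,v)\le\Lambda$ are joined by a $K$-regular walk of weight at most $(1+\eta)\dist(u,v)$.
\end{theorem}

\subsection{Construction}

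The \emph{level-$i$ detour} at $x$ follows a shortest path from $x$ to a nearest vertex of $S_i$ and returns along the same path. These two paths are its \emph{halves}. Put $\gamma=\eta/(2J)$.

\begin{algorithm}[H]
\caption{A regular walk (used only in the analysis)}\label{alg:walk}
\begin{enumerate}\itemsep0em
\item Let $P$ be a shortest $u$--$v$ path.
\item For $i=J,J-1,\dots,1$:
\begin{enumerate}\itemsep0em
\item In each $S_i$-segment of $P$, set aside the first and last edge. Scan the remaining edges and close a \emph{block} whenever its level-$i$ load reaches $M$.
\item In each block $Q$, insert a level-$i$ detour $R$ such that
\[
w(R)\le\gamma\,w(Q)\quad\text{and}\quad\mu_j(R)\le\gamma\,\mu_j(Q)\ \text{ for all } j>i .
\]
\end{enumerate}
\end{enumerate}
\end{algorithm}

\textbf{A guided tour of the analysis.} A block of load $M$ has a point whose distance to $S_i$ is at most a $1/M$ fraction of the block's weight. So making one level regular is cheap. The danger is that the detours of level $i$ spoil the higher levels, which have already been treated. A constant-factor loss per level would be far too much. We choose the position of the detour at random, in proportion to the level-$i$ load. This one distribution makes the detour small compared with its block in weight and in every higher load at once.

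\subsection{Proving the guarantees of Algorithm~\ref{alg:walk}}

\begin{lemma}[Load of a detour]\label{lem:detour}
Suppose $0<r_i(x)\le2\Lambda$, and let $R$ be the level-$i$ detour at $x$. Each half of $R$ has level-$i$ load at most $Z/2$. Moreover, $\mu_j(R)\le2Z\,r_i(x)/r_j(x)$ for all $j>i$.
\end{lemma}
\begin{proof}
Along the first half, $r_i$ equals the remaining distance to its end. The last edge has load $1$. Any other edge lowers $r_i$ from some $a$ to some $a'\ge1$, and its load is $\min\{1,(a-a')/a'\}\le\log(a/a')$. The sum is at most $1+\log r_i(x)\le Z/2$.

If $r_i(x)\le r_j(x)/2$, then $r_j\ge r_j(x)/2$ throughout $R$. Hence $\mu_j(R)\le4r_i(x)/r_j(x)$, which suffices because $Z\ge2$. Otherwise $\mu_j(R)\le\mu_i(R)\le Z\le2Z\,r_i(x)/r_j(x)$.
\end{proof}

\begin{lemma}[Placing a detour]\label{lem:place}
Let $i\ge1$, and let $Q$ be a walk that avoids $S_i$, with $\mu_i(Q)\ge M$ and $w(Q)\le2\Lambda$. Some vertex $x$ of $Q$ has $0<r_i(x)\le2\Lambda$ and a level-$i$ detour that satisfies Step 2(b).
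\end{lemma}
\begin{proof}
Choose an edge $e$ of $Q$ with probability $\mu_i(e)/\mu_i(Q)$, and let $x$ be an end of $e$ with $r_i(x)=r_i(e)$. This value is positive and finite. For $j>i$ we have $r_j(x)\ge r_j(e)\ge r_i(e)$. Since $\mu_i(e)r_i(e)=\min\{r_i(e),w(e)\}$, it follows that
\[
\mu_i(e)\,r_i(x)\le w(e),\qquad
\mu_i(e)\,\frac{r_i(x)}{r_j(x)}\le\frac{\min\{r_i(e),w(e)\}}{r_j(e)}\le\mu_j(e).
\]
Summing over the edges gives
\[
\E[r_i(x)]\le\frac{w(Q)}M,\qquad
\E\Big[\frac{r_i(x)}{r_j(x)}\Big]\le\frac{\mu_j(Q)}M\quad(j>i).
\]
These are at most $J$ nonnegative random variables. By Markov's inequality and a union bound, some outcome exceeds none of the bounds by more than a factor $2J$. For that outcome, $w(R)=2r_i(x)\le4Jw(Q)/M\le\gamma w(Q)$, and in particular $r_i(x)\le2\Lambda$. Lemma~\ref{lem:detour} now gives $\mu_j(R)\le4JZ\mu_j(Q)/M\le\gamma\mu_j(Q)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:regular}]
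The blocks of one iteration use disjoint positions of $P$, so the iteration multiplies $w(P)$ by at most $1+\gamma$. We have $(1+\gamma)^J\le e^{\eta/2}\le1+\eta\le2$. This proves the weight bound, and shows inductively that $w(P)\le2\Lambda$ throughout. Blocks avoid $S_i$ because the first and last edge of each segment were set aside. Therefore Lemma~\ref{lem:place} always applies.

Consider the walk just after iteration $i$. Each block had load below $M+1$, and the leftover part of each segment had load below $M$. A new $S_i$-segment consists of at most two halves of detours and a piece of an old segment. That piece runs between two consecutive insertion points, or between an end of the old segment and the nearest insertion point, or is a whole segment without blocks. In each case its load is at most $2M+2$. So every $S_i$-segment now has level-$i$ load at most $2M+2+Z\le3M$.

Now consider a later iteration $i'<i$. Since $S_i\subseteq S_{i'}$, each of its blocks lies inside one $S_i$-segment. By Step 2(b), the detours inserted into that segment multiply its level-$i$ load by at most $1+\gamma$. New visits to $S_i$ only split the segment further. At the end, every $S_i$-segment has load at most $3M(1+\gamma)^J\le K$.
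\end{proof}

\section{Parallel Computation of Local Distances}\label{sec:pipeline}

This section proves the following theorem. Its case $b=n$, $\eta=\eps$ is Theorem~\ref{thm:apsp}.

\begin{theorem}[Local distances]\label{thm:local}
Let $G$ have $N\le n$ vertices, maximum degree at most $b\le n$, and integer weights in $[1,n^{O(1)}]$. Let $n^{-2}\le\eta\le1$. For some $g=\Theta(\eta^{-1}\log^3n)$, we can compute in
\[
O(\log n+\log(bg)\log g)\ \text{ time and }\ N(bg)^{O(1)}\ \text{ work}
\]
a graph $H$ of maximum degree at most $b$ with the following properties.
\begin{enumerate}\itemsep0em
\item Every edge of $H$ comes with a walk in $G$ that has the same ends, the same weight, and $(bg)^{O(1)}$ edges.
\item With high probability, whenever $0<\dist(u,v)<\infty$ and $|B(u,10\dist(u,v))|\le b$, the graph $H$ has an edge $\{u,v\}$ of weight at most $(1+\eta)\dist(u,v)$.
\end{enumerate}
\end{theorem}

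\subsection{Construction}

\textbf{Choosing the constants.} Let $\Lambda=n^{O(1)}$ bound all finite distances. Let $K=O(\eta^{-1}\log^3n)$ be the value in Theorem~\ref{thm:regular} for $\lceil2\log(4n)\rceil$ levels. Let $g$ be the least power of two with $g\ge16K+5$, and let $J$ be the least power of two with $g^J\ge4b$. Then $J\le2\log(4n)$, so Theorem~\ref{thm:regular} provides $K$-regular walks. Also $g^J\le\max\{g,16b^2\}$, so $J\log g=O(\log(bg))$. Put $\Delta_t=g^{t+1}$.

For levels $i<j$, the operation $\Close_{i,j}(X)$ first replaces $X$ by $\trim_{\Delta_{j-i}}(X)$. It then repeats
\[
X\gets\trim_{\Delta_{j-i}}(X\cup X^2)
\]
exactly $2\log g$ times.

Call $(i,t)$ a \emph{window} if $t$ is a power of two, $i\ge0$ is a multiple of $t$, and $i+t\le J$. Write $j(i,t)=\min\{i+2t,J\}$. For each window we compute two graphs on $S_i$.

\begin{algorithm}[H]
\caption{One run of the pipeline}\label{alg:pipe}
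\begin{enumerate}\itemsep0em
\item Put $S_0=V$. For $0\le j<J$, include each vertex of $S_j$ in $S_{j+1}$ independently with probability $1/g$.
\item For every window $(i,t)$, compute the following graphs.
\begin{enumerate}\itemsep0em
\item If $i=0$, then $A_{0,t}=\Close_{0,\,j(0,t)}(G)$.
\item If $i>0$, let $i'$ be the largest multiple of $2t$ smaller than $i$. Then $A_{i,t}$ is the restriction of $\Close_{i',\,j(i,t)}(A_{i',2t}\cup E_{i',\,i-i'})$ to $S_i$.
\item If $t=1$, then $E_{i,1}=\Close_{i,i+1}(A_{i,1})$.
\item If $t>1$, then $E_{i,t}=\Close_{i,i+t}(A_{i,t}\cup E_{i,t/2}\cup E_{i+t/2,\,t/2})$.
\end{enumerate}
\item Output $E_{0,J}$.
\end{enumerate}
\end{algorithm}

In Step 2(b) we have $t\le J/2$ and $i-i'\in\{t,2t\}$. So $(i',2t)$ and $(i',i-i')$ are windows, and
\begin{equation}\label{eq:windows}
i'<i<j(i,t)\le j(i',2t)\le i'+4t .
\end{equation}

\textbf{A guided tour of the analysis.} The graph $E_{i,t}$ holds the distances between level-$i$ landmarks that are close compared with their distance to $S_{i+t}$. The graph $A_{i,t}$ holds only the individual links of a regular walk at level $i$, but it looks twice as many levels ahead. This lookahead creates slack in the schedule. A large window is slow, but it starts from a level that was reached long ago, and its result is not needed until much later.

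\subsection{Proving the approximation guarantee}

Fix $u,v$ as in Theorem~\ref{thm:local}, and put $d=\dist(u,v)$. We need the following two properties of the hierarchy:
\begin{gather}
|\{y\in S_i:\dist(x,y)<r_j(x)\}|\le\Delta_{j-i}\quad\text{for all $x$ and all } 0\le i<j\le J,\label{eq:sparse}\\
S_J\cap B(u,10d)=\emptyset.\label{eq:miss}
\end{gather}
Condition on $S_i$ and order its vertices by distance from $x$. If~\eqref{eq:sparse} fails for $x,i,j$, then the first $\Delta_{j-i}$ of them all miss $S_j$. This has probability at most $e^{-g}$. So~\eqref{eq:sparse} fails with probability at most $NJ^2e^{-g}\le1/4$. Property~\eqref{eq:miss} fails with probability at most $bg^{-J}\le1/4$. Both hold with probability at least $1/2$, and we assume them for the rest of this subsection.

Fix a $K$-regular $u$--$v$ walk $P$ of weight at most $(1+\eta)d$. Call a walk $Q$ \emph{$j$-light} if $\mu_j(Q)\le1/4$. Subwalks of a $j$-light walk are $j$-light, and a $j$-light walk is $j'$-light for all $j'\ge j$. By~\eqref{eq:miss} we have $r_J>8d$ along $P$, so $P$ is $J$-light. Every nonempty $j$-light walk $Q$ satisfies
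\begin{equation}\label{eq:light}
2w(Q)<r_j(x)\qquad\text{for every vertex $x$ of $Q$.}
\end{equation}
To see this, let $r$ be the maximum of $r_j$ on $Q$; the case $r=\infty$ is trivial. No edge of $Q$ has load $1$, so $w(Q)\le r\mu_j(Q)\le r/4$. Hence $r_j(x)\ge r-w(Q)\ge3w(Q)$.

A graph is \emph{valid on $S_i$} if each of its edges joins two vertices of $S_i$ and has the weight of some walk between them in $G$. Unions, squaring and trimming preserve validity.

\begin{lemma}[Closure]\label{lem:close}
Let $X$ be valid on $S_i$, and let $x\ne y$. Suppose $X$ contains an $x$--$y$ walk with at most $g^2$ edges and weight at most $\lambda$, where $2\lambda<r_j(x)$. Then $\Close_{i,j}(X)$ has an edge $\{x,y\}$ of weight at most $\lambda$.
\end{lemma}
\begin{proof}
We may take the walk to be a simple path. Each vertex $z$ on it has $r_j(z)\ge r_j(x)-\lambda>\lambda$. By validity and~\eqref{eq:sparse}, at all times $z$ has at most $\Delta_{j-i}$ neighbors along edges of weight at most $\lambda$. So trimming never loses a connection of weight at most $\lambda$ between two vertices of the path. By induction, after $p$ squarings the ends of every subpath with at most $2^p$ edges are joined by an edge that is no heavier than the subpath. Take $p=2\log g$.
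\end{proof}

A graph \emph{covers} a subwalk $Q$ of $P$ if $Q$ is closed, or if the graph has an edge of weight at most $w(Q)$ between the ends of $Q$.

\begin{definition}[Tables]
Let $i<j$, and let $X$ be valid on $S_i$.
\begin{itemize}\itemsep0em
\item $X$ is an \emph{$(i,j)$-link table} if it covers every $j$-light $S_i$-segment of $P$ with both ends in $S_i$.
\item $X$ is an \emph{$(i,j)$-distance table} if it covers every $j$-light subwalk of $P$ with both ends in $S_i$.
\end{itemize}
\end{definition}

An $(i,j)$-link table is also an $(i,j')$-link table for $i<j'\le j$.

\begin{lemma}[Combining tables]\label{lem:rules}
Let $A$ be an $(i,j)$-link table. In parts (b) and (c), let $i<\ell<j$ and let $E$ be an $(i,\ell)$-distance table.
\begin{enumerate}\itemsep0em
\item[(a)] If $j=i+1$, then $\Close_{i,j}(A)$ is an $(i,j)$-distance table.
\item[(b)] The restriction of $\Close_{i,j}(A\cup E)$ to $S_\ell$ is an $(\ell,j)$-link table.
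\item[(c)] If $E'$ is an $(\ell,j)$-distance table, then $\Close_{i,j}(A\cup E\cup E')$ is an $(i,j)$-distance table.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $Q$ be a subwalk that the claimed table must cover, with distinct ends $x,y$. It is $j$-light, and $x,y\in S_i$. By~\eqref{eq:light} and Lemma~\ref{lem:close}, it suffices to find an $x$--$y$ walk in the input of $\Close_{i,j}$ with at most $g^2$ edges and weight at most $w(Q)$.

(a) The table $A$ covers all $S_i$-segments of $Q$, which gives an $x$--$y$ walk in $A$ of weight at most $w(Q)$. Its vertices lie in $S_i$, at distance less than $r_{i+1}(x)$ from $x$. By~\eqref{eq:sparse}, at most $\Delta_1=g^2$ of them are distinct. Remove the cycles.

For (b) and (c), let $R$ be any subwalk of $Q$ with ends in $S_i$ and no interior visit to $S_\ell$. Regularity gives $\mu_\ell(R)\le K$. We split $R$ greedily. Take the longest initial run of $S_i$-segments that is $\ell$-light, possibly empty, and then the next $S_i$-segment, if there is one. Repeat on the remainder. The run is covered by $E$. The single segment is $j$-light, so it is covered by $A$. Every repetition except possibly the last consumes level-$\ell$ load more than $1/4$. Hence $R$ splits into at most $8K+2$ pieces, each covered by $A\cup E$.

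In (b), $Q$ is an $S_\ell$-segment, so we can take $R=Q$. In (c), the same works if $Q$ avoids $S_\ell$. Otherwise cut $Q$ at its first and last visits to $S_\ell$. The middle part is covered by $E'$, and we split the two outer parts as above. This gives at most $16K+5\le g$ pieces.
\end{proof}

\begin{lemma}\label{lem:correct}
For every window, $A_{i,t}$ is an $(i,j(i,t))$-link table and $E_{i,t}$ is an $(i,i+t)$-distance table. In particular, $E_{0,J}$ has an edge $\{u,v\}$ of weight at most $(1+\eta)d$.
\end{lemma}
\begin{proof}
We use induction in the order of the schedule given in Lemma~\ref{lem:schedule} below. The $S_0$-segments of $P$ are edges of $G$, so Step 2(a) is correct by~\eqref{eq:light} and Lemma~\ref{lem:close}. Step 2(b) is correct by~\eqref{eq:windows} and Lemma~\ref{lem:rules}(b). Steps 2(c) and 2(d) are parts (a) and (c) of that lemma. Finally, $P$ is $J$-light, so $E_{0,J}$ covers it.
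\end{proof}

\subsection{Scheduling the pipeline}

\begin{lemma}\label{lem:schedule}
Algorithm~\ref{alg:pipe} runs in $O(\log n+J\log^2g)$ time and $N(bg)^{O(1)}$ work.
\end{lemma}
\begin{proof}
Give each of the $O(J)$ graphs its own processors and memory. In $O(\log n)$ time, sample the hierarchy, distribute it and the parameters to the processors, and perform the first trimming of $G$ in each Step 2(a). Then start a clock.

By~\eqref{eq:windows}, $A_{i,t}$ has degree at most $\Delta_{4t}$. So every graph that arises while computing $A_{i,t}$ or $E_{i,t}$ has degree $g^{O(t)}$. Each of these two tasks consists of $O(\log g)$ operations from Lemma~\ref{lem:local}. It therefore takes time at most $t\tau$, for a suitable $\tau=O(\log^2g)$. Each result is used by at most three other tasks, and we write a separate copy for each. Measuring time in units of $\tau$, we compute
\[
A_{i,t}\ \text{ during }\ [\,8i+4t,\ 8i+5t\,],\qquad
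E_{i,t}\ \text{ during }\ [\,8i+9t-2,\ 8i+10t-2\,].
\]
All inputs are ready in time:
\begin{itemize}\itemsep0em
\item For $A_{i,t}$ with $i>0$, the input $A_{i',2t}$ is finished at $8i'+10t\le8i+2t$. The input $E_{i',i-i'}$ is finished at $8i+2(i-i')-2\le8i+4t$.
\item For $E_{i,t}$, the input $A_{i,t}$ is finished at $8i+5t\le8i+9t-2$. If $t>1$, the input $E_{i+t/2,t/2}$ is finished at $8i+9t-2$, and $E_{i,t/2}$ is finished earlier.
\end{itemize}
Thus $E_{0,J}$ is finished within $10J$ units. Each task uses $Ng^{O(J)}=N(bg)^{O(1)}$ processors.
\end{proof}

The walk behind each edge can be recovered afterwards. We prove this in Appendix~\ref{sec:deferred}.

\begin{lemma}\label{lem:walks}
With $O(\log n)$ additional time and $N(bg)^{O(1)}$ work, every edge of $E_{0,J}$ can be expanded into a walk in $G$ with the same ends, the same weight, and $(bg)^{O(1)}$ edges.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
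Perform $O(\log n)$ independent runs in parallel, and let $H$ be $\trim_b$ of the union of their outputs. By Lemma~\ref{lem:correct}, each run finds the required edge for a given pair $u,v$ with probability at least $1/2$. With high probability, every pair is served by some run. The edge has weight at most $2d$. All edges at $u$ or $v$ of at most this weight lead into $B(u,3d)$, which has at most $b$ vertices. So the connection survives trimming. The remaining claims follow from Lemmas~\ref{lem:schedule} and~\ref{lem:walks}, since $J\log g=O(\log(bg))$.
\end{proof}

\section{Parallel $(1+\eps)$-SSSP}\label{sec:sssp}

We now prove Theorem~\ref{thm:tradeoff}. We will apply Theorem~\ref{thm:local} to a shrinking sequence of vertex sets. The graphs on these sets may be dense, so we only ever compute their lightest edges.

\subsection{Preliminary: lightest edges and pivots}

The first tool is standard, and its proof is in Appendix~\ref{sec:deferred}.

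\begin{lemma}[Source detection]\label{lem:detect}
Let $F$ be a graph with $m'\ge n-1$ edges, let $U$ be a set of vertices, and let $h,b\le n$. Consider the graph on $U$ whose edge weights are the finite $h$-hop distances in $F$. We can find the $b$ lightest edges at each of its vertices, with the corresponding paths in $F$, in $O(h\log n)$ time and $m'(bh\log n)^{O(1)}$ work.
\end{lemma}

The second tool connects each vertex to a nearby member of a much smaller set. To avoid a global step for each squaring, we put every vertex that is read too often into that set.

\begin{lemma}[Pivots]\label{lem:pivot}
Let $X$ be a graph on $N$ vertices with positive weights, where $\log^4n\le b<N\le n$. Suppose the $b$ lightest edges at each vertex are given, and let $z=O(\log\log n)$. In $O(\log n+z\log b)$ time and $N(b2^z)^{O(1)}$ work, we can compute a set $U$ and labels $p(x)$ such that, with high probability:
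\begin{enumerate}\itemsep0em
\item $|U|\le N/\sqrt b$.
\item Each finite $p(x)$ comes with a walk in $X$ from $x$ to $U$ of weight $p(x)$ and with $O(2^z)$ edges.
\item If $x$ reaches $b$ other vertices by walks with at most $2^z$ edges and weight at most $\lambda$, then $p(x)\le\lambda$.
\end{enumerate}
\end{lemma}
\begin{proof}
Sample a set $U_0$ at rate $1/(4\sqrt b)$. Start with $U=U_0$, with $p=0$ on $U$, and with $p=\infty$ elsewhere. We maintain a directed graph $Y$, initially $X$ with both orientations of each edge. To \emph{relax} means to set $p(x)\gets\min\{p(x),w(x,y)+p(y)\}$ for all arcs $(x,y)$ of $Y$ simultaneously. A \emph{cleanup} has four steps:
\begin{enumerate}\itemsep0em
\item[(i)] Each vertex keeps only its $b$ lightest outgoing arcs.
\item[(ii)] Each vertex of in-degree more than $b^2$ joins $U$ and gets label $0$.
\item[(iii)] Relax.
\item[(iv)] Delete all arcs that enter the vertices found in (ii).
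\end{enumerate}
Perform one cleanup; the result of its step (i) is the given input. Then repeat $z$ times: relax, set $Y\gets Y\cup Y^2$, and clean up.

The arcs of $Y$ never depend on $U_0$. So with high probability, every vertex that keeps $b$ arcs in step (i) has one that enters $U_0$; each such event fails with probability at most $e^{-\sqrt b/4}$. Each cleanup adds at most $N/b$ vertices to $U$. By a Chernoff bound, $|U_0|\le N/(2\sqrt b)$ with high probability. Since $z+1\le\sqrt b/2$, this proves the first claim.

We show that after $t$ repetitions, every simple $x$--$y$ path in $X$ with between $1$ and $2^t$ edges and weight $\lambda$ satisfies
\[
p(x)\le\lambda,\quad\text{or}\quad Y\text{ has an arc $(x,y)$ of weight at most }\lambda. \tag{$*$}
\]
A cleanup preserves $(*)$. If step (i) removes the last such arc, then $x$ keeps $b$ arcs that are no heavier. One of them enters $U_0$, so step (iii) gives $p(x)\le\lambda$. If step (iv) removes the arc, then step (iii) has already given $p(x)\le\lambda$.

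For the inductive step, split the path into two parts with at most $2^t$ edges each, and apply $(*)$ to both. If the label alternative holds for the first part, we are done. If it holds for the second part only, the relaxation gives $p(x)\le\lambda$. Otherwise both arcs exist, and $Y^2$ has the required arc.

Now suppose that $p(x)>\lambda$ in the third claim. By $(*)$, $x$ has $b$ arcs of weight at most $\lambda$ after the last cleanup. One enters $U_0$, which contradicts step (iii).

The first cleanup takes $O(1)$ global steps. After a cleanup, all degrees are at most $b^2$, so each repetition takes $O(\log b)$ time by Lemma~\ref{lem:local}. We store the walks explicitly with the arcs and labels. They have $O(2^z)$ edges, and copying them adds $O(z)=O(\log b)$ time per repetition.
\end{proof}

\subsection{Hopset algorithm}

Put
\[
b=\lceil n^{1/k}\rceil,\quad \eta=\frac{\eps}{8k},\quad \kappa=\Big\lceil\frac{40}{\eta}\Big\rceil,\quad h_j=(4\kappa+4)^j,\quad \beta=2h_{2k-2}+1=O(k/\eps)^{2k}.
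\]
We may assume $\beta\le n$, since otherwise the empty hopset and plain Bellman--Ford prove Theorem~\ref{thm:tradeoff}. Thus $\eta\ge1/n$. Also $b\ge\log^4n$, because $k\le\log\log n$. Choose $z=O(\log\log n)$ with $2^z\ge2+2\log_{10/9}(2nW)$.

\begin{algorithm}[H]
\caption{Hopset}\label{alg:hopset}
\begin{enumerate}\itemsep0em
\item Put $F_0=G$ and $V_0=V$.
\item For $j=0,1,\dots$:
\begin{enumerate}\itemsep0em
\item Let $G_j$ be the graph on $V_j$ that joins two vertices if their $h_j$-hop distance in $F_j$ is at most $2nW$, with this distance as the weight. Find the $b$ lightest edges at each vertex by Lemma~\ref{lem:detect}.
\item Compute $H_j$ by applying Theorem~\ref{thm:local} to $\trim_b(G_j)$.
\item If $|V_j|\le b$, output $F_{j+1}=F_j\cup H_j$ and stop.
\item Apply Lemma~\ref{lem:pivot} to $G_j\cup H_j$, and let $V_{j+1}$ be the resulting set. For each $x\in V_j\setminus V_{j+1}$, create a \emph{pivot edge} of weight $p(x)$ from $x$ to the end of its walk.
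\item Let $F_{j+1}$ consist of $F_j$, $H_j$ and the pivot edges.
\end{enumerate}
\end{enumerate}
\end{algorithm}

We assume that all calls succeed. Each phase shrinks $V_j$ by a factor $\sqrt b$, so the last phase $L$ satisfies $L\le2k-2$. At most $\sum_j(b+1)|V_j|=O(n^{1+1/k})$ edges are added. Every edge added in phase $j$ comes with a walk of the same weight in $F_j$, obtained by expanding the edges of $G_j$. Hence no distance decreases.

\begin{lemma}\label{lem:invariant}
For all $j\le L$ and $u,v\in V$, the graph $F_j$ contains a $u$--$v$ walk of weight at most $(1+2\eta)^j\dist_G(u,v)$ whose $V_j$-segments have at most $h_j$ edges each. Moreover, the added edges form a $(1+\eps,\beta)$-hopset.
\end{lemma}
\begin{proof}
Note that $(1+2\eta)^{2k}\le e^{\eps/2}\le1+\eps\le2$. The case $j=0$ is trivial. Assume the statement for $j$, and let $d_j$ denote distance in $G_j$. The walks in the statement have weight at most $2nW$. So each of their $V_j$-segments with distinct ends in $V_j$ gives an edge of $G_j$ that is no heavier. In particular, $G_j$ is connected and has diameter at most $2nW$.

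For $x\in V_j$, let $\rho(x)$ be the $d_j$-distance from $x$ to its $b$-th nearest other vertex, or $\infty$ if $|V_j|\le b$. At most $b$ vertices lie at distance less than $\rho(x)$ from $x$, and $\rho(y)\ge\rho(x)-d_j(x,y)$.

\emph{Short pairs.} Suppose $0<10d_j(x,y)<\rho(x)$, and consider an edge of a shortest $x$--$y$ path in $G_j$. All edges that share an end with it and are no heavier lie within distance $2d_j(x,y)$ of $x$. So the path survives in $\trim_b(G_j)$. Balls only shrink under trimming. By Theorem~\ref{thm:local}, $H_j$ has an edge $\{x,y\}$ of weight at most $(1+\eta)d_j(x,y)$.

\emph{Steps.} We follow a shortest path of $G_j$ toward a vertex $y$ in steps. A step from $x$ uses $H_j$ to reach the last vertex $x'$ of the path with $10d_j(x,x')<\rho(x)$. Unless $x'=y$, it then takes the next edge of the path. A step uses at most one edge of $H_j$ and one of $G_j$, and it costs at most $1+\eta$ times the distance by which it advances. It either reaches $y$ or advances by at least $\rho(x)/10$.

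\emph{Pivots.} Let $j<L$, and let $y$ be one of the $b$ nearest other vertices of $x$. Every vertex $x''$ on a shortest $x$--$y$ path has $\rho(x'')\ge\rho(x)-d_j(x,x'')\ge d_j(x'',y)$. So each step removes at least a tenth of the remaining distance. Positive distances are at least $1$, so we reach $y$ with at most $2^z$ edges and weight at most $2\rho(x)$. Lemma~\ref{lem:pivot} gives $p(x)\le2\rho(x)$.

\emph{The new walk.} Take the walk for $u,v$ in $F_j$. If it avoids $V_j$, it has at most $h_j$ edges, and we keep it. Otherwise let $x$ and $y$ be its first and last visits to $V_j$. The parts before $x$ and after $y$ have at most $h_j$ edges each, and we keep them. The part between $x$ and $y$ has weight at least $d_j(x,y)$, and we replace it as follows.

If $j=L$, then $\rho=\infty$, and one edge of $H_L$ suffices (or none, if $x=y$). The resulting walk has at most $2h_L+1\le\beta$ edges and weight at most $(1+\eps)\dist_G(u,v)$. This is the hopset property.

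If $j<L$, follow a shortest $x$--$y$ path of $G_j$ in steps. Split all steps but the last into groups of $\kappa$ consecutive steps and a remainder of fewer than $\kappa$. In each group, choose the step whose starting vertex $a$ has the least $\rho(a)$. If $a\notin V_{j+1}$, insert a trip along the pivot edge of $a$ and back. The group advances by at least $\kappa\rho(a)/10$, and the trip costs at most $4\rho(a)$. This is at most $\eta$ times the advance. So the new middle part has weight at most $(1+2\eta)d_j(x,y)$.

Expand each edge of $G_j$ into at most $h_j$ edges of $F_j$, so that a step has at most $2h_j$ edges. A $V_{j+1}$-segment of the new walk is contained in at most $2\kappa$ steps, two pivot edges, and the two outer parts. It therefore has at most $4\kappa h_j+2+2h_j\le h_{j+1}$ edges.
\end{proof}

\subsection{Extracting the tree}

\begin{proof}[Proof of Theorem~\ref{thm:tradeoff}]
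Run Algorithm~\ref{alg:hopset}, followed by $\beta$ rounds of Bellman--Ford from $s$ in $F_{L+1}$. By Lemma~\ref{lem:invariant}, this gives labels with $\delta(s)=0$ and $\delta(v)\le(1+\eps)\dist_G(s,v)$. Each $v\ne s$ also has a parent edge $e=\{\pi(v),v\}$ with
\begin{equation}\label{eq:parent}
\delta(v)\ge\delta(\pi(v))+w(e).
\end{equation}

For $j=L,\dots,0$, we move the parent edges from $F_{j+1}$ into $F_j$. Replace the parent edge of each $v$ by its walk in $F_j$ from $\pi(v)$ to $v$; an edge of $F_j$ is its own walk. At each position after the first, the walk offers the vertex there a label and a parent edge. The label is $\delta(\pi(v))$ plus the weight of the prefix, and the parent edge is the last edge of the prefix. Every vertex other than $s$ accepts its smallest offer.

By~\eqref{eq:parent}, $v$ receives an offer of at most $\delta(v)$, so no label increases. Suppose $x$ accepts the value $\lambda$ along an edge $\{y,x\}$. Then $y$ was offered $\lambda-w(y,x)$, or it is the start of the walk and already had this label. In both cases its new label is at most $\lambda-w(y,x)$. So~\eqref{eq:parent} is preserved.

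At the end, all parent edges belong to $G$. Labels strictly decrease toward parents, so these edges form a spanning tree $T$ rooted at $s$. Summing~\eqref{eq:parent} gives $\dist_T(s,v)\le\delta(v)$.

It remains to bound the cost. Source detection, Bellman--Ford and the tree extraction use $O(\beta)$ global steps in total. Steps 2(b) and 2(d) take
\[
O\big(\log n+\log(bg)\log g+\log b\log\log n\big)
\]
time in each of the at most $2k$ phases. We have $k\log b=O(\log n)$, $\log g=O(\log\log n+\log\frac1\eps)$ and $\beta\ge k/\eps$. The total time is therefore $O((\beta+\log\log n)\log n)$.

Each $F_j$ has $m+O(nb)$ edges, and each stored walk has $(bg\beta)^{O(1)}$ edges. Since $g\le(b\beta)^{O(1)}$ and $\log n\le b$, the total work is $m\cdot(n^{1/k}\beta)^{O(1)}$.
\end{proof}

\appendix

\section{Deferred proofs}\label{sec:deferred}

\begin{proof}[Proof of Lemma~\ref{lem:local}]
Every vertex has its own $\Delta^{O(1)}$ processors, which sort and broadcast among themselves in $O(\log\Delta)$ time. Vertices exchange data only through twin slots, so there are no access conflicts. A union concatenates the slot arrays and shifts the twin addresses. For a restriction, each slot learns the mark of the other end from its twin.

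To square, each vertex $x$ forms all ordered pairs $(a,c)$ of its distinct occupied slots. Let $\bar a$ and $\bar c$ be their twins. Vertex $x$ writes the combined edge into position $(\bar a,c)$ of a $\Delta\times\Delta$ array at the owner of $\bar a$. The twin of this record is position $(\bar c,a)$ at the owner of $\bar c$. All of these addresses are distinct and known to $x$.

To trim, each vertex sorts its slots and marks its lightest edges. Ties between parallel edges are broken by the smaller of their two slot addresses, so both ends make the same choice. Twins exchange marks, each vertex compacts the surviving slots, and twins exchange their new addresses. For directed graphs, each slot also stores an orientation.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:walks}]
Divide the clocked part of the run into $D=O(J\log g)$ \emph{ticks} of length $\Theta(\log g)$. Align the operations of Lemma~\ref{lem:local} with the ticks, so that no operation uses a result completed in the same tick. This changes $\tau$ by only a constant factor.

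Regard an occupied slot as an oriented edge. Each slot produced by an operation is a copy of an earlier slot or the concatenation of two earlier slots. We record the corresponding pointers. Pad this structure with copies and empty walks, so that each record of tick $a$ is the concatenation of two records of tick $a-1$. The records of tick $0$ are oriented edges of $G$ or empty. Every output edge is thus a walk with at most $2^D=(bg)^{O(1)}$ edges.

For each $\sigma\in\{0,1\}^D$, make a private copy of the structure. In it, each record of tick $a$ keeps only its first or its second pointer, according to $\sigma_a$. Each copy is a forest, so we can find the roots of all records in $O(\log n)$ time. For an output edge, list its nonempty roots in the lexicographic order of $(\sigma_D,\dots,\sigma_1)$. This list is its walk. The copies have total size $N(bg)^{O(1)}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:detect}]
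For a vertex $x$ of $F$, order the members of $U$ that are reachable within $t$ hops by their $t$-hop distance from $x$, breaking ties by ID. Let $\mathcal L_t(x)$ be the first $b+1$ of them.

Suppose $y\in\mathcal L_{t+1}(x)$. Let $x'$ be the second vertex of an optimal walk from $x$ to $y$ with at most $t+1$ edges, or let $x'=x$ if that walk has at most $t$ edges. Then $y\in\mathcal L_t(x')$. Otherwise, all $b+1$ members of $\mathcal L_t(x')$ would precede $y$ in the order at $x$.

Hence $\mathcal L_{t+1}(x)$ and its distances are obtained by merging the lists of $x$ and its neighbors, after adding the edge weights, and keeping the best $b+1$ distinct members. This takes $O(1)$ global steps, including copying the paths. For $x\in U$, the list $\mathcal L_h(x)$ consists of $x$ itself and the required edges.
\end{proof}

\end{document}
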